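# A uniform maximum principle for the linearized Boltzmann equation, and the Knudsen layer in arbitrary smooth domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an $L^\infty$ estimate for the steady linearized hard-sphere Boltzmann equation whose constant is independent of the Knudsen number $\varepsilon$. It holds in every smooth bounded domain of $\mathbb R^3$, convex or not. We use it to justify the Navier–Stokes–Fourier limit of the nonlinear equation, together with its Knudsen layer, uniformly up to the boundary and the grazing set. The fluid solution may be large, provided it is nondegenerate. For in-flow data the error is $O(\varepsilon)$, which is optimal. For diffuse reflection we obtain the velocity-slip, thermal-creep and temperature-jump conditions with error $O(\varepsilon^2)$. We also prove the $L^\infty$ diffusive expansion for neutron transport in general smooth domains, which was left open by Wu and Guo.

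## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be bounded and connected, with $C^\infty$ boundary. Let $\mathcal M[\rho,u,T]$ be the Maxwellian with density $\rho$, velocity $u$ and temperature $T$, and let $\mu=\mathcal M[1,0,1]$. With $F=\mu+\varepsilon\sqrt\mu f$, the steady hard-sphere Boltzmann equation $\varepsilon v\cdot\nabla_xF=Q(F,F)$ becomes
$$\varepsilon v\cdot\nabla f+Lf=\varepsilon\Gamma(f,f).\tag{1.1}$$

The classical theory ([So], and [BLP] for linear transport) predicts that $f$ is the sum of a fluid solution and a half-space boundary layer, up to $O(\varepsilon)$. Wu and Guo [WG] showed that this prediction fails in $L^\infty$ at a curved boundary, already for neutron transport in a disk. They repaired it in the disk by adding a curvature term to the half-space problem, and observed that a general domain would need a new theory.

To my knowledge, the best previous results are the following.

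* **Neutron transport.** $L^\infty$ expansions are known in the disk [WG], the annulus [WYG], smooth convex domains [GW1, W2] and convex polygons [OW2]. In general non-convex domains only $L^2$ convergence is known, at rate $\varepsilon^{1/2}$ [GW2].
* **Boltzmann, in-flow data.** $L^\infty$ convergence is known only in a disk or ball ([W1], see [OW1, §2.1]). For general domains and small data, Ouyang and Wu [OW1] prove $L^2$ convergence at rate $\varepsilon^{1/2}$. Their $L^\infty$ bound on the remainder is $O(\varepsilon^{-1/2})$.
* **Boltzmann, diffuse reflection.** For small data, $L^2$ convergence holds in general domains [EGKM], and $L^\infty$ convergence holds in convex domains at rate $\varepsilon^{1/3-\delta}$ [WO]. Slip conditions have been justified in a flat channel [DLYZ]. Thermal creep appears in the $L^2$ theory of the ghost effect [EGMW], in a different scaling.

We remove the convexity and smallness assumptions and reach the optimal rate. There are two new ingredients.

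The first is Theorem 1, an $L^\infty$ estimate with no loss in $\varepsilon$. On balls whose radius is a large multiple of the mean free path, the local entropy inequality makes the non-fluid part of a solution small compared with the solution. The same then follows for its pressure and its boundary trace. The velocity and temperature are recovered by duality with a localized Stokes problem.

The second is a layer that needs no curvature term and no higher-order corrector. We take the collision term from the *flat* half-space problem and transport it along the *true* rays.

The double Duhamel iteration in Lemma 1 is from [Gu]. Stokes test functions were used for global estimates in [OW1], following [GW2]. The passage through intermediate scales is in the spirit of [AL]. Logarithmic singularities like the one in Lemma 5 were studied in [CLT].

## 2. Results

### Notation

Let $n$ be the **inward** unit normal and $\gamma_-=\{(y,v):y\in\partial\Omega,\ v\cdot n>0\}$. Let $d$ be the signed distance to $\partial\Omega$, positive inside. Fix a small $r_0$ such that $d(x)$ and the nearest boundary point $y(x)$ are smooth for $|d|\le2r_0$.

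We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2_v$, and $\nu(v)$ for the collision frequency, so that $L=\nu-K$. Put $|f|_\nu^2=\langle\nu f,f\rangle$ and $|f|_\beta=\operatorname{ess\,sup}_v\langle v\rangle^\beta|f|$. The norm $\|f\|_\beta$ of $L^\infty_\beta$ is the essential supremum of $|f|_\beta$ in the space variable.

Fix $\beta\ge3$. Solutions are sought in the Banach space
$$X=\{f\in L^\infty_\beta:\ v\cdot\nabla f\in L^\infty_{\beta-1}\}.$$
Its elements have traces bounded by $\|f\|_\beta$, and they satisfy Green's and Duhamel's formulas. Constants in $\lesssim$ never depend on $\varepsilon$.

The kernel of $L$ consists of the functions
$$\mathfrak m(p,u,\theta)=\Big(p+u\cdot v+\theta\,\tfrac{|v|^2-5}2\Big)\sqrt\mu ,$$
whose density is $p-\theta$. Let $P$ be the orthogonal projection onto $\ker L$, and $f^\perp=f-Pf$. Set
$$A=\big(v\otimes v-\tfrac{|v|^2}3I\big)\sqrt\mu,\qquad B=v\tfrac{|v|^2-5}{2}\sqrt\mu,\qquad \hat A=L^{-1}A,\qquad \hat B=L^{-1}B .$$
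The viscosity $\sigma>0$ and the conductivity $\kappa>0$ are defined by
$$\langle\hat A_{ij},A_{kl}\rangle=\sigma(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}),\qquad\langle\hat B_i,B_j\rangle=\tfrac52\kappa\delta_{ij}.$$

### The maximum principle

Let $Jf(y)=\sqrt{2\pi}\int_{v\cdot n<0}f\sqrt\mu\,|v\cdot n|\,dv$, so that $J\sqrt\mu=1$. For $\alpha=0$ (in-flow) or $\alpha=1$ (diffuse reflection), consider
$$\varepsilon v\cdot\nabla R+LR=S,\qquad R-\alpha(JR)\sqrt\mu=h\ \text{ on }\gamma_-.\tag{2.1}$$
When $\alpha=1$ we impose the necessary compatibility condition and a normalization:
$$\iint S\sqrt\mu+\varepsilon\int_{\gamma_-}h\sqrt\mu\;v\cdot n=0,\qquad\iint R\sqrt\mu=0.\tag{2.2}$$

Put $\omega=(1+d/\varepsilon)^{-3}$. We measure the source by
$$[S]=\inf\Big\{\Big\|\frac{S_1}{\varepsilon^2+\omega}\Big\|_{\beta-1}+\|\nu^{-1/2}S_2\|_{L^6_xL^2_v}+\varepsilon\|S_2\|_{\beta-1}\ :\ S=S_1+\varepsilon S_2,\ PS_2=0\Big\}.$$
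Note that $\|S\|_{\beta-1}\lesssim[S]\le\varepsilon^{-2}\|S\|_{\beta-1}$.

**Theorem 1.** *There are $\varepsilon_0,C>0$, depending only on $\Omega$ and $\beta$, with the following property. For $\varepsilon\le\varepsilon_0$, $S\in L^\infty_{\beta-1}$ and $h\in L^\infty_\beta$, problem (2.1), with (2.2) if $\alpha=1$, has a unique solution $R\in X$, and*
$$\|R\|_\beta\le C\big(\|h\|_\beta+[S]\big).$$

The nonlinearity satisfies $[\varepsilon\Gamma(f,f')]\lesssim\|f\|_\beta\|f'\|_\beta$. Hence, by contraction, every small in-flow datum $g\in L^\infty_\beta$, however rough, gives a solution of (1.1) with $\|f\|_\beta\lesssim\|g\|_\beta$ uniformly in $\varepsilon$.

### The fluid and the layer

The Navier–Stokes–Fourier system is
$$u_0\cdot\nabla u_0+\nabla\mathfrak p=\sigma\Delta u_0,\qquad\operatorname{div}u_0=0,\qquad u_0\cdot\nabla\theta_0=\kappa\Delta\theta_0.\tag{2.3}$$
A solution that is smooth on $\bar\Omega$ is *nondegenerate* if the linearized system
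$$\operatorname{div}(u_0\otimes u+u\otimes u_0)+\nabla q=\sigma\Delta u,\quad\operatorname{div}u=0,\quad\operatorname{div}(u_0\theta+\theta_0u)=\kappa\Delta\theta\tag{2.4}$$
has no nonzero solution $(u,\theta)\in H^1_0$. For small boundary velocity of zero total flux and any boundary temperature, a nondegenerate solution exists.

For a unit vector $n$, data $b$ and a mass flux $j\in\mathbb R$, the flat Milne problem is
$$v\cdot n\,\partial_\eta\Phi+L\Phi=0\ \ (\eta>0),\qquad\Phi(0,v)=b(v)\ \ (v\cdot n>0),\qquad\langle v\cdot n\sqrt\mu,\Phi\rangle=j .$$
It has a unique bounded solution. There are $\Phi_\infty\in\ker L$ and a universal $a>0$ such that, for every $\gamma\ge3$,
$$|\Phi_\infty|_\gamma+\sup_\eta e^{a\eta}|\Phi(\eta)-\Phi_\infty|_\gamma\le C_\gamma(|b|_\gamma+|j|).\tag{2.5}$$
See [BCN, GP] and the start of Section 6.

Given such a solution at each $y\in\partial\Omega$, with $n=n(y)$, put $\Psi(y,\eta,v)=\Phi-\Phi_\infty$. The classical layer is
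$$\Psi^\varepsilon(x,v)=\mathbf 1_{d(x)<r_0}\,\Psi\big(y(x),d(x)/\varepsilon,v\big).$$
Let $s_b=\inf\{s>0:x-\varepsilon sv\notin\Omega\}$ and $x_b=x-\varepsilon s_bv$. **Our layer** is
$$\mathcal B^\varepsilon(x,v)=e^{-\nu s_b}\,\Psi(x_b,0,v)+\int_0^{s_b}e^{-\nu s}(K\Psi^\varepsilon)(x-\varepsilon sv,v)\,ds.\tag{2.6}$$

### In-flow data

Let $g\in C^\infty(\partial\Omega\times\mathbb R^3)$, with all derivatives rapidly decreasing in $v$. We show in Section 6 that there is exactly one function $j(y)$ with the following two properties:

* $\int_{\partial\Omega}j=0$;
* the Milne solutions with data $(g(y,\cdot),j(y))$ have limits $\mathfrak m(p_0,u_b(y),\theta_b(y))$ with $p_0$ constant.

These Milne solutions define $\Psi$ and $\mathcal B^\varepsilon$.

**Theorem 2.** *Let $(u_0,\theta_0)$ be any nondegenerate solution of (2.3) with boundary values $(u_b,\theta_b)$, and let $f_0=\mathfrak m(p_0,u_0,\theta_0)$. For small $\varepsilon$, equation (1.1) has a solution with $f^\varepsilon=g$ on $\gamma_-$ and*
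$$\|f^\varepsilon-f_0-\mathcal B^\varepsilon\|_\beta\le C\varepsilon .$$
*It is unique in an $L^\infty_\beta$-ball about $f_0+\mathcal B^\varepsilon$ whose radius is independent of $\varepsilon$. If the incoming distribution is nonnegative, then $F^\varepsilon\geq 0$. The rate cannot be improved in general. Moreover, for every $k\geq0$,*
$$\sup_x\int\langle v\rangle^k|\mathcal B^\varepsilon-\Psi^\varepsilon|\,dv\le C_k\varepsilon.\tag{2.7}$$

By (2.7), the classical flat layer gives every macroscopic quantity to order $\varepsilon$, uniformly up to the wall. The order-one effect of curvature is confined to the last free flight.

### Diffuse reflection

Let $u_w$ and $\theta_w$ be smooth on $\partial\Omega$, with $u_w\cdot n=0$. We require that:

* on $\gamma_-$, $F(y,\cdot)$ is a multiple of $\mathcal M[1,\varepsilon u_w,1+\varepsilon\theta_w]$;
* $\int F\,v\cdot n\,dv=0$ on $\partial\Omega$, and $\iint F=|\Omega|$.

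**Theorem 3.** *Let $(u_0,\theta_0)$ be any nondegenerate solution of (2.3) with boundary values $(u_w,\theta_w)$. Let $p_0$ be the mean of $\theta_0$, and set*
$$\rho_0=p_0-\theta_0,\qquad D=\nabla u_0+\nabla u_0^T,\qquad G=\hat A:\nabla u_0+\hat B\cdot\nabla\theta_0 .$$
*Define $\mathcal B^\varepsilon$ from the Milne solutions with data $(G,0)$. Then there are smooth $\rho_1,u_1,\theta_1$, independent of $\varepsilon$, and for small $\varepsilon$ a solution $F^\varepsilon\ge0$, such that*
$$\Big\|\frac{F^\varepsilon-\mathcal M[1+\varepsilon\rho_0+\varepsilon^2\rho_1,\ \varepsilon u_0+\varepsilon^2u_1,\ 1+\varepsilon\theta_0+\varepsilon^2\theta_1]}{\varepsilon\sqrt\mu}+\varepsilon(G-\mathcal B^\varepsilon)\Big\|_\beta\le C\varepsilon^2 .$$
*The pair $(u_1,\theta_1)$ solves an inhomogeneous form of (2.4), given in Section 7, with the slip and jump conditions*
$$u_1=a_1(Dn)_{\rm tan}+a_2\nabla_{\rm tan}\theta_w,\qquad\theta_1=a_3\,\partial_n\theta_0+a_4\,n\cdot Dn\qquad\text{on }\partial\Omega.\tag{2.8}$$
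*The constants $a_i$ are universal. Local uniqueness and (2.7) hold as in Theorem 2.*

### Neutron transport

Let $\Omega\subset\mathbb R^m$, $m\in\{2,3\}$, be smooth and bounded. Let $w\in\mathbb S^{m-1}$, and let a bar denote the average in $w$. For smooth $g$, consider the problem of [WG]:
$$\varepsilon w\cdot\nabla u^\varepsilon+u^\varepsilon-\bar u^\varepsilon=0,\qquad u^\varepsilon=g\ \text{ on }\gamma_-.$$
Let $\Phi$ be the bounded solution of $w\cdot n\,\partial_\eta\Phi+\Phi-\bar\Phi=0$ with incoming data $g(y,\cdot)$. Let $U$ be the harmonic function with boundary values $\Phi_\infty(y)$. Define $\mathcal B^\varepsilon$ by (2.6), with $\nu=1$ and $Kf=\bar f$.

**Theorem 4.** $\ \|u^\varepsilon-U-\mathcal B^\varepsilon\|_{L^\infty}+\|\bar u^\varepsilon-U-\bar\Psi^\varepsilon\|_{L^\infty}\le C\varepsilon$.

## 3. Standard facts

**The collision operator** ([CIP, Ch. 7], [GPS], [BGL]). We have $\nu_0\langle v\rangle\le\nu\lesssim\langle v\rangle$ for some $\nu_0>0$. The explicit kernel $k$ of $K$ satisfies
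$$|k(v,\xi)|\le\mathsf k(v-\xi),\qquad|\nabla_vk(v,\xi)|\lesssim\frac{\langle v\rangle}{|v-\xi|}\mathsf k(v-\xi),\qquad\mathsf k(z)=\frac{Ce^{-c|z|^2}}{|z|}.\tag{3.1}$$
In particular $K$ is bounded on each $L^\infty_\gamma$, and from $L^2_v$ to $L^\infty_v$.

The operator $L$ is self-adjoint and commutes with $O(3)$, and $\langle Lf,f\rangle\gtrsim|f^\perp|_\nu^2$. On $(\ker L)^\perp$ we have $|L^{-1}f|_\gamma\lesssim|f|_{\gamma-1}$ for $\gamma\geq3$.

We take $\Gamma$ symmetric. It satisfies $P\Gamma=0$ and
$$|\Gamma(f,f')|_{\gamma-1}\lesssim|f|_\gamma|f'|_\gamma,\qquad\|\nu^{-1/2}\Gamma(f,f')\|_{L^2_v}\lesssim|f|_\nu|f'|_\nu.\tag{3.2}$$
Its gain part $\Gamma_+$ obeys the first bound, and also $|\Gamma_+(\sqrt\mu,f)|_\gamma\lesssim|f|_\gamma$.

For $f=\mathfrak m(p,u,\theta)$ and $f'=\mathfrak m(p',u',\theta')$ we have $2\Gamma(f,f')=L(ff'/\sqrt\mu)$. Gaussian integration then gives
$$\langle2\Gamma(f,f'),\hat A\rangle=u\otimes u'+u'\otimes u-\tfrac23(u\cdot u')I,\quad\langle2\Gamma(f,f'),\hat B\rangle=\tfrac52(u\theta'+u'\theta),\quad\langle vf,f\rangle=2pu.\tag{3.3}$$

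**The Stokes and Laplace equations** ([Ga, Ch. IV]). For $(\psi,\psi_0)\in L^2(\Omega;\mathbb R^3\times\mathbb R)$, solve
$$-\sigma\Delta\varphi+\nabla\pi=\psi,\quad\operatorname{div}\varphi=0,\quad-\tfrac52\kappa\Delta\zeta=\psi_0,\quad(\varphi,\zeta)|_{\partial\Omega}=0,\quad\int_\Omega\pi=0.\tag{3.4}$$
Put $H_1=|\nabla\varphi|+|\pi|+|\nabla\zeta|$ and $H_2=|\nabla^2\varphi|+|\nabla\pi|+|\nabla^2\zeta|$. For $1<q\le2$, Cattabriga's estimates and the trace theorem give
$$\|H_1\|_{L^q}\lesssim\|(\psi,\psi_0)\|_{W^{-1,q}},\qquad\|H_2\|_{L^2}+\sup_{0\le t\le r_0}\|H_1\|_{L^4(\{d=t\})}\lesssim\|(\psi,\psi_0)\|_{L^2}.\tag{3.5}$$
Write $\Omega_r(x)=\Omega\cap B_r(x)$. Suppose that $z\in\bar\Omega$, $r\le\operatorname{diam}\Omega$, and $(\psi,\psi_0)=0$ in $\Omega_r(z)$. Then interior and boundary regularity give
$$H_1(z)+rH_2(z)\lesssim r^{-3/q}\|H_1\|_{L^q(\Omega_r(z))}.\tag{3.6}$$

**Nečas' inequality** ([Ga, §III.3]). If $p_V$ is the mean of $p$ over $V$, then
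$$\|p-p_V\|_{L^2(V)}\lesssim\sup\Big\{\int p\operatorname{div}w:\ w\in H^1_0(V),\ \|\nabla w\|_{L^2}\le1\Big\}.\tag{3.7}$$
This holds for $V=\Omega$. It also holds uniformly for $V=\Omega_r(x)$ with $x\in\bar\Omega$ and $r\le r_0$, because for small $r_0$ these sets are star-shaped with respect to a ball of radius comparable to $r$.

## 4. Proof of Theorem 1

Write $\|R\|=\|R\|_\beta$. For $x\in\bar\Omega$ define
$$\{R\}_{x,r}=\Big(r^{-3}\int_{\Omega_r(x)}|R|_\nu^2\Big)^{1/2},\qquad N_r=\sup_{x}\{R\}_{x,r}.$$
We use the same braces for functions of $x$ alone. By covering, $N_{r'}\lesssim N_r$ for $r'\ge r$. Let $\|R\|_{L^2_\nu}^2=\int_\Omega|R|_\nu^2$.

### 4.1 From local $L^2$ bounds to $L^\infty$

For $t\in[0,1]$ consider
$$\varepsilon v\cdot\nabla R+\nu R-tKR=S,\qquad R-t\alpha(JR)\sqrt\mu=h\ \text{ on }\gamma_-.\tag{4.1}$$

**Lemma 1.** *For small $\varepsilon$, every solution $R\in X$ of (4.1) satisfies $\|R\|\lesssim\|h\|+\|S\|_{\beta-1}+N_\varepsilon$.*

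*Proof.* Let $Tq=\int_0^{s_b}e^{-\nu s}q(x-\varepsilon sv,v)\,ds$, so that $\|Tq\|\le\|q/\nu\|$. Then
$$R=R_0+tTKR,\qquad R_0=e^{-\nu s_b}\big(h+t\alpha(JR)\sqrt\mu\big)(x_b,v)+TS .$$

Fix $\lambda\ge1$ and $\delta\in(0,1)$, and split the integral defining $TKR$ at $s=\delta$. For $s>\delta$, use $|KR(z,\xi)|\lesssim|R(z)|_\nu$ and substitute $z=x-\varepsilon s\xi$. This gives, for $x\in\bar\Omega$,
$$\int_{|\xi|\le\lambda}|TKR(x,\xi)|\,d\xi\lesssim\delta\lambda^3\|R\|+\int_\delta^\infty\frac{e^{-\nu_0s}}{(\varepsilon s)^3}\int_{\Omega_{\lambda\varepsilon s}(x)}|R|_\nu\,dz\,ds\lesssim\delta\lambda^3\|R\|+C_{\lambda,\delta}N_\varepsilon .$$

Restrict the kernel of $\nu^{-1}K$ to $|v|\le\lambda/2$ and $1/\lambda\le|v-\xi|\le\lambda/2$. The restricted kernel is bounded and supported in $|\xi|\le\lambda$. By (3.1), the norm of the discarded part on $L^\infty_\beta$ tends to $0$ as $\lambda\to\infty$. The same holds for the part $|v|>\lambda$ of $J$. Choosing first $\lambda$ and then $\delta$, we obtain, for every $\delta'>0$,
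$$\|TKTKR\|+\|JTKR\|_{L^\infty}\le\delta'\|R\|+C_{\delta'}N_\varepsilon .$$

At an outgoing boundary point, the interior ball condition gives $\nu s_b\gtrsim|v\cdot n|/(\varepsilon|v|)$. Hence
$$\|JR_0\|_{L^\infty}\le C(\|h\|+\|S\|_{\beta-1})+o(1)\|JR\|_{L^\infty}\qquad(\varepsilon\to0).$$
The identity $JR=JR_0+tJTKR$ now bounds $JR$, and therefore $R_0$, by a constant times $\|h\|+\|S\|_{\beta-1}+\delta'\|R\|+C_{\delta'}N_\varepsilon$. Insert this in $R=R_0+tTKR_0+t^2TKTKR$ and take $\delta'$ small. ∎

### 4.2 Entropy and pressure

Let $R\in X$ solve (2.1), and fix a decomposition $S=S_1+\varepsilon S_2$ with $PS_2=0$. Put
$$\mathcal D_1=\|h\|+\Big\|\frac{S_1}{\varepsilon^2+\omega}\Big\|_{\beta-1},\qquad\mathcal D_2=\|\nu^{-1/2}S_2\|_{L^6_xL^2_v}+\varepsilon\|S_2\|_{\beta-1},$$
$$\mathcal D=\mathcal D_1+\mathcal D_2,\qquad\mathcal E^2=\mathcal D_1(\mathcal D_1+\|R\|)+\varepsilon\mathcal D_2^2 .$$
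Write $PR=\mathfrak m(p,u,\theta)$ and $\bar p=p_\Omega$. Define the boundary defect $\mathfrak b\geq0$ by
$$\mathfrak b(y)^2=\int_{\mathbb R^3}\big|R-\alpha(JR)\sqrt\mu\big|^2|v\cdot n|\,dv .$$

**Lemma 2.** *For $x\in\bar\Omega$ and $r\le2\operatorname{diam}\Omega$,*
$$r^{-2}\int_{\partial\Omega\cap B_r(x)}\mathfrak b^2+\frac r\varepsilon\{R^\perp\}_{x,r}^2\lesssim\big(\{p\}_{x,2r}+\{R^\perp\}_{x,2r}\big)\{R\}_{x,2r}+\mathcal E^2.\tag{4.2}$$
*For $r\le r_0$,*
$$\{p-p_{\Omega_r(x)}\}_{x,r}\lesssim\{R^\perp\}_{x,r}+(\varepsilon/r)^{1/2}\mathcal E.\tag{4.3}$$
*Globally,*
$$\|\mathfrak b\|_{L^2(\partial\Omega)}+\varepsilon^{-1/2}\big(\|R^\perp\|_{L^2_\nu}+\|p-\bar p\|_{L^2}\big)+(1-\alpha)|\bar p|\lesssim\mathcal E.\tag{4.4}$$

*Proof.* Let $\chi$ be a cutoff equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with $|\nabla\chi|\le2/r$. Testing (2.1) with $\chi^2R$ gives
$$-\frac\varepsilon2\int_{\partial\Omega}\chi^2\langle v\cdot nR,R\rangle+\int\chi^2\langle LR,R\rangle=\frac\varepsilon2\int\nabla\chi^2\cdot\langle vR,R\rangle+\int\chi^2\langle S,R\rangle .$$
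We estimate the terms in turn.

* On outgoing velocities, $R-(JR)\sqrt\mu$ is orthogonal to $\sqrt\mu$ for the measure $|v\cdot n|\,dv$. Hence $-\langle v\cdot nR,R\rangle\ge\mathfrak b^2-C\mathcal E^2$.
* By (3.3), $|\langle vR,R\rangle|\lesssim(|p|+|R^\perp|_\nu)|R|_\nu$.
* Since $\int_{\Omega_{2r}(x)}(\varepsilon^2+\omega)\lesssim\varepsilon r^2$, the $S_1$ term is $O(\varepsilon r^2\mathcal D_1\|R\|)$.
* The $S_2$ term is $\varepsilon\int\chi^2\langle S_2,R^\perp\rangle$. By Young's and Hölder's inequalities it is at most $\delta\int\chi^2|R^\perp|_\nu^2+C_\delta\varepsilon^2r^2\mathcal D_2^2$.

Using the coercivity of $L$ and dividing by $\varepsilon r^2$ proves (4.2). Taking $\chi\equiv1$ bounds $\mathfrak b$ and $R^\perp$ as in (4.4).

The momentum balance is
$$\nabla p+\operatorname{div}\langle A,R^\perp\rangle=\varepsilon^{-1}\langle S_1,v\sqrt\mu\rangle .$$
For $w\in H_0^1(\Omega_r(x))$, Hardy's inequality in $\Omega$ gives
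$$\varepsilon^{-1}\int(\varepsilon^2+\omega)|w|\le\big\|(\varepsilon^2+\omega)d/\varepsilon\big\|_{L^2(\Omega_r(x))}\|w/d\|_{L^2}\lesssim\varepsilon^{1/2}r\|\nabla w\|_{L^2}.$$
So (3.7) yields (4.3) and, with $V=\Omega$, the bound on $p-\bar p$.

If $\alpha=0$, test (2.1) with $x\cdot v\sqrt\mu$. This gives $|\int p|\lesssim\|\mathfrak b\|_{L^2}+\mathcal D_1$. ∎

### 4.3 Duality

For a solution of (3.4), set
$$\Xi_0=\mathfrak m(0,\varphi,\zeta),\qquad\Xi_1=\hat A:\nabla\varphi+\hat B\cdot\nabla\zeta-\pi\sqrt\mu,$$
$$\mathsf H=\|H_1\|_{L^{6/5}}+\sup_{0\le t\le r_0}(1+t/\varepsilon)^{-1/2}\int_{\{d=t\}}H_1 .$$

**Lemma 3.**
$$\Big|\int(u\cdot\psi+\theta\psi_0)-\int\langle S_2,\Xi_1\rangle\Big|\lesssim\int_\Omega|R^\perp|_\nu H_2+\int_{\partial\Omega}\mathfrak bH_1+\mathcal D_1\mathsf H .$$
*Moreover, $|\int\langle S_2,\Xi_1\rangle|\lesssim\mathcal D_2\mathsf H$.*

*Proof.* Since $\operatorname{div}\varphi=0$, we have $v\cdot\nabla\Xi_0=L\Xi_1$. Therefore
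$$(-\varepsilon v\cdot\nabla+L)(\Xi_0+\varepsilon\Xi_1)=-\varepsilon^2v\cdot\nabla\Xi_1 .$$
The fluxes of $\Xi_1$ are
$$\langle v\sqrt\mu,\Xi_1\rangle=0,\qquad\langle v\otimes v\sqrt\mu,\Xi_1\rangle=\sigma(\nabla\varphi+\nabla\varphi^T)-\pi I,\qquad\langle B,\Xi_1\rangle=\tfrac52\kappa\nabla\zeta .$$
Hence $-\langle PR,v\cdot\nabla\Xi_1\rangle=u\cdot\psi+\theta\psi_0$. As $\Xi_0=0$ on $\partial\Omega$, Green's formula gives
$$\int(u\cdot\psi+\theta\psi_0)=\int\langle R^\perp,v\cdot\nabla\Xi_1\rangle+\int_{\partial\Omega}\langle R,v\cdot n\,\Xi_1\rangle+\varepsilon^{-2}\int\langle S_1,\Xi_0+\varepsilon\Xi_1\rangle+\int\langle S_2,\Xi_1\rangle .$$

In the boundary term we may replace $R$ by $R-\alpha(JR)\sqrt\mu$, because $\langle v\sqrt\mu,\Xi_1\rangle=0$.

For the $S_1$ term, integration along normals gives $\int_{\{d=t\}}(|\varphi|+|\zeta|)\lesssim t(1+t/\varepsilon)^{1/2}\mathsf H$. Also $\omega\lesssim\varepsilon^2$ where $d\ge r_0$, and $\|(\varphi,\zeta)\|_{L^1}\lesssim\mathsf H$. So this term is at most a constant times
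$$\mathcal D_1\mathsf H\Big(1+\varepsilon^{-2}\int_0^\infty(1+t/\varepsilon)^{-5/2}(t+\varepsilon)\,dt\Big)\lesssim\mathcal D_1\mathsf H .$$
The last assertion is Hölder's inequality. ∎

**Lemma 4.** *Let $\varepsilon\le\ell\le r_0$ and $x_0\in\bar\Omega$, and put $d_0=d(x_0)+\ell$. Let $(\psi,\psi_0)$ be supported in $\Omega_\ell(x_0)$, with $L^2$ norm $\ell^{-3/2}$. Then $\mathsf H\lesssim1$. Moreover, for $r=|z-x_0|\ge2\ell$,*
$$H_1(z)\lesssim r^{-2}(d_0/r)^{1/2},\qquad H_2(z)\lesssim r^{-3}(r/\ell)^{1/8}.\tag{4.5}$$

*Proof.* The data have $L^1$ norm $O(1)$. Morrey's inequality gives $|w|\lesssim d^{1/2}\|\nabla w\|_{L^6}$ for $w\in W_0^{1,6}$. So (3.5) yields $\|H_1\|_{L^{6/5}}\lesssim d_0^{1/2}$.

The data also have $L^{24/23}$ norm $O(\ell^{-1/8})$, and $W^{1,8/3}\subset L^{24}$. So $\|H_1\|_{L^{8/5}}\lesssim\ell^{-1/8}$. Applying (3.6) on $\Omega_{r/2}(z)$ with these two exponents proves (4.5).

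It remains to integrate $H_1$ over $\{d=t\}$. The part in $B_{2\ell}(x_0)$ contributes $O(1)$, by the $L^4$ bound in (3.5). A dyadic shell $r\le|z-x_0|<2r$ with $r\ge2\ell$ contributes $O((d_0/r)^{1/2})$. Such a shell meets $\{d=t\}$ only if $d_0\le2r+t+\ell$, which implies $d_0/r\lesssim1+t/\ell$. The geometric sum is therefore $O((1+t/\ell)^{1/2})$. ∎

### 4.4 The a priori estimate

If $\alpha=1$, replace $R$ by $R-\bar p\sqrt\mu$. This solves (2.1) with the same data and has $\bar p=0$.

Let $M$ be a large constant and $\ell=M\varepsilon\le r_0$. Implicit constants in Steps 1–4 do not depend on $M$. We claim that, if $M$ is large enough,
$$N_\ell\le M^3\mathcal D.\tag{4.6}$$

Suppose not, and normalize so that $N_\ell=1$ and $\mathcal D<M^{-3}$. Since $N_\varepsilon\le M^{3/2}N_\ell$, Lemma 1 gives $\|R\|\lesssim M^{3/2}$. Hence $\mathcal E\lesssim M^{-1/2}$.

*Step 1: the non-fluid part.* We have $N_{2r}\lesssim1$ for $r\ge\ell$. So (4.2) gives
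$$\{R^\perp\}_{x,r}\lesssim(\varepsilon/r)^{1/2}\qquad(\ell\le r\le2\operatorname{diam}\Omega).\tag{4.7}$$

*Step 2: the pressure.* By (4.3) and (4.7), $\{p-p_{\Omega_r(x)}\}_{x,r}\lesssim(\varepsilon/r)^{1/2}$ for $\ell\le r\le r_0$. Sum the differences of consecutive means over $r=2^i\ell\le r_0$, and compare the last mean with $\bar p$ using (4.4). Since $|\bar p|\lesssim\mathcal E$, we get
$$\sup_x\{p\}_{x,\ell}\lesssim M^{-1/2}.$$

*Step 3: the boundary defect.* Insert Steps 1 and 2 into (4.2) with $r=\ell$. After a covering argument,
$$r^{-2}\int_{\partial\Omega\cap B_r(x)}\mathfrak b^2\lesssim M^{-1/2}\qquad(r\ge\ell).\tag{4.8}$$

*Step 4: velocity and temperature.* Fix $x_0$. Choose $(\psi,\psi_0)$ as in Lemma 4 with $\int(u\cdot\psi+\theta\psi_0)=\{(u,\theta)\}_{x_0,\ell}$. Split the integrals in Lemma 3 into $B_{2\ell}(x_0)$, where we use (3.5), and dyadic shells $r=2^i\ell$, where we use (4.5). By (4.7) and (4.8),
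$$\int_\Omega|R^\perp|_\nu H_2\lesssim\sum_{r\geq\ell}\Big(\frac\varepsilon r\Big)^{1/2}\Big(\frac r\ell\Big)^{1/8}\lesssim M^{-1/2},$$
$$\int_{\partial\Omega}\mathfrak bH_1\lesssim M^{-1/4}\Big(1+\sum_{r\gtrsim d_0}\Big(\frac{d_0}r\Big)^{1/2}\Big)\lesssim M^{-1/4}.$$
In the second line we used that only shells with $r\gtrsim d_0$ meet $\partial\Omega$. Lemma 3 now gives $\{(u,\theta)\}_{x_0,\ell}\lesssim M^{-1/4}$.

Steps 1, 2 and 4 show that $1=N_\ell\lesssim M^{-1/4}$, which is false for large $M$. This proves (4.6).

Fix such an $M$. Lemma 1 and (4.6) give $\|R\|\lesssim\mathcal D$. For the original $R$, taking the infimum over decompositions of $S$,
$$\|R-\alpha\bar p\sqrt\mu\|\lesssim\|h\|+[S].\tag{4.9}$$
When $\alpha=1$, the zero-mass condition in (2.2) bounds $|\bar p|$ by the left side. This proves the estimate of Theorem 1, and uniqueness.

### 4.5 Existence

Problem (4.1) is uniquely solvable for $t=0$. For $t\le t_0<1$, test it with $R$ and use $\nu-tK=(1-t)\nu+tL$. With $\mathcal D_0=\|h\|+\|S\|_{\beta-1}$, this gives
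$$(1-t_0)\|R\|^2_{L^2_\nu}\lesssim\mathcal D_0(\mathcal D_0+\|R\|).$$
Lemma 1 then yields $\|R\|_X\le C_{\varepsilon,t_0}\mathcal D_0$. By the method of continuity, (4.1) has a solution $R_t$ for every $t<1$.

The function $R_t$ solves (2.1) with data
$$S-(1-t)KR_t,\qquad h-(1-t)\alpha(JR_t)\sqrt\mu .$$
If $\alpha=1$, both these data and $(S,h)$ satisfy the compatibility condition. Since $K\sqrt\mu=\nu\sqrt\mu$, subtraction gives
$$\iint\nu\sqrt\mu\,R_t+\frac{\varepsilon}{\sqrt{2\pi}}\int_{\partial\Omega}JR_t=0 .$$
This linear functional is bounded, and positive on $\sqrt\mu$. So on its kernel (4.9) controls $\|R\|$ itself.

In both cases, $\|R_t\|\le C_\varepsilon(\mathcal D_0+(1-t)\|R_t\|)$, so $R_t$ stays bounded as $t\to1$. The same estimate applied to differences gives $\|R_t-R_{t'}\|\le C_\varepsilon(2-t-t')\mathcal D_0$. The limit as $t\to1$ solves (2.1). If $\alpha=1$, subtract a multiple of $\sqrt\mu$ to normalize it. Theorem 1 is proved. ∎

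## 5. Linearization about a large flow

**Proposition.** *Let $(u_0,\theta_0)$ be nondegenerate and $f_0=\mathfrak m(p_0,u_0,\theta_0)$. Then Theorem 1 holds with $L$ replaced by $L-2\varepsilon\Gamma(f_0,\cdot)$, and with constants depending also on $f_0$.*

*Proof.* For $\mathsf U=(u,\theta)\in L^2$, define $\mathcal C\mathsf U$ by duality with (3.4):
$$\int\mathcal C\mathsf U\cdot(\psi,\psi_0)=\int(u_0\otimes u+u\otimes u_0):\nabla\varphi+\tfrac52(u_0\theta+\theta_0u)\cdot\nabla\zeta .$$
Thus $\mathcal C\mathsf U\in H_0^1$ solves the Stokes and Laplace equations forced by the convection terms of (2.4). So $\mathcal C$ is compact on $L^2$, and its fixed points solve (2.4). Nondegeneracy gives $\|\mathsf U\|_{L^2}\lesssim\|\mathsf U-\mathcal C\mathsf U\|_{L^2}$.

Let $t\in[0,1]$, and let $R$ solve the problem with operator $L-2t\varepsilon\Gamma(f_0,\cdot)$ and data of size $\mathcal D$. This is (2.1) with $2t\Gamma(f_0,R)$ added to $S_2$. Theorem 1, (3.2) and interpolation give
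$$\|R\|\lesssim\mathcal D+\|R\|_{L^2_\nu}^{1/3}\|R\|^{2/3}+\varepsilon\|R\|,\qquad\text{so}\qquad\|R\|\lesssim\mathcal D+\|R\|_{L^2_\nu}.$$

Let $\mathsf U=(u,\theta)$ be the velocity and temperature of $R$. Put $\mathcal F^2=\mathcal D(\mathcal D+\|R\|)+\varepsilon\|R\|^2$, so that $\mathcal E\lesssim\mathcal F$. When $\alpha=1$, the zero-mass condition says that $\bar p$ is the mean of $\theta$. So in both cases (4.4) gives
$$\|R\|\lesssim\mathcal F+\|\mathsf U\|_{L^2}.\tag{5.1}$$

Next apply Lemma 3 with any $(\psi,\psi_0)$ of unit $L^2$ norm. By (3.2) and (3.3),
$$\int\langle2\Gamma(f_0,R),\Xi_1\rangle=\int\mathcal C\mathsf U\cdot(\psi,\psi_0)+O(\|R^\perp\|_{L^2_\nu}).$$
Together with (3.5) and (4.4), this yields
$$\|\mathsf U-t\,\mathcal C\mathsf U\|_{L^2}\lesssim\mathcal F.\tag{5.2}$$
For $t=1$, (5.1), (5.2) and nondegeneracy give $\|R\|\lesssim\mathcal F$. Hence $\|R\|\lesssim\mathcal D$ for small $\varepsilon$.

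For every $t$, they give $\|R\|\lesssim\mathcal D+\|\mathcal C\mathsf U\|_{L^2}$, and the map $R\mapsto\mathcal C\mathsf U$ is compact. So the operators $R\mapsto(S,h)$, from $X$ to $L^\infty_{\beta-1}\times L^\infty_\beta$, form a continuous path of semi-Fredholm operators. When $\alpha=1$, we restrict both spaces by (2.2). By Theorem 1 the index is $0$ at $t=0$, so it is $0$ at $t=1$. There the operator is injective, hence invertible. ∎

## 6. The Knudsen layer

Write $\xi_n=\xi\cdot n$, and take $a\le\nu_0/4$. The function $|z|^{-1}$ is locally integrable on planes. Hence, for $\gamma\geq0$ and any function $\phi\ge0$ on $\mathbb R$,
$$\int\mathsf k(v-\xi)\langle\xi\rangle^{-\gamma}\phi(\xi_n)\,d\xi\le C_\gamma\langle v\rangle^{-\gamma}\int_{\mathbb R}e^{-c(t-v_n)^2/2}\phi(t)\,dt.\tag{6.1}$$

Let $\Psi=\Phi-\Phi_\infty$ have incoming values $b$, and put $W=K\Psi$. Duhamel's formula reads
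$$\Psi(\eta,\xi)=\int_0^\infty e^{-\nu s}I_0(s)\,ds,\qquad I_0(s)=\begin{cases}W(\eta-s\xi_n,\xi),&\eta-s\xi_n>0,\\ \nu(\xi)\,b(\xi),&\eta-s\xi_n<0.\end{cases}\tag{6.2}$$

For completeness, we derive (2.5) from the $L^2$ theory of [BCN], which bounds $\Phi_\infty$ and $\|e^{a\eta}\Psi\|_{L^2_{\eta,v}}$. Apply $K$ to (6.2) and use (6.1):
$$|W(\eta)|_0\lesssim e^{-\nu_0\eta}|b|_0+\int_0^\infty\Big(1+\log^+\frac1{|\eta-\eta'|}\Big)e^{-\nu_0|\eta-\eta'|/2}\|\Psi(\eta')\|_{L^2_v}\,d\eta'.$$
By Cauchy–Schwarz this is $O(e^{-a\eta})$. Each further use of (6.2) gains one power of $\langle v\rangle$, up to the weight of $b$.

**The choice of $j$ in Theorem 2.** Let $E$ be the Milne solution with data $(0,1)$. By symmetry its limit is $\mathfrak m(p_e,n,\theta_e)$, where $p_e$ and $\theta_e$ are universal. By (3.3),
$$2p_e=\langle v_nE,E\rangle|_{\eta=0}-2\int_0^\infty\langle LE,E\rangle\,d\eta,$$
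and both terms on the right are nonpositive. If $p_e=0$, then $LE=0$. So $E$ is a constant element of $\ker L$ that vanishes for $v_n>0$. Then $E=0$, which contradicts its unit flux. Thus $p_e<0$.

Let $p_g(y)$ be the limiting pressure for the data $(g(y,\cdot),0)$. The two conditions on $j$ hold exactly when $p_0$ is the mean of $p_g$ over $\partial\Omega$ and $j=(p_0-p_g)/p_e$.

**Dependence on $y$.** Locally, choose smooth rotations $O(y)$ with $O(y)e_3=n(y)$. In Theorems 2 and 3, the rotated data $g(y,O(y)\cdot)$ and $G(y,O(y)\cdot)$ are smooth in $y$ with values in every $L^\infty_\gamma$. For $G$ this follows from the equivariance of $\hat A$ and $\hat B$.

By linearity and (2.5), $\Phi_\infty$ and $e^{a\eta}\Psi(y,\eta,O(y)\cdot)$ are smooth in $y$ in the same sense, uniformly in $\eta$. The incoming value of $\Psi$ is $b=g-\Phi_\infty$ or $b=G-\Phi_\infty$. It is defined for all $v$, and it is Lipschitz in $y$ with values in every $L^\infty_\gamma$.

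In the rest of this section, $Y\preceq Z$ means $|Y|\le C_\gamma\langle\xi\rangle^{-\gamma}Z$ for every $\gamma$, where $\xi$ is the velocity variable.

**Lemma 5.** *We have $|W|+|\nabla_yW|\preceq e^{-a\eta}$ and $\partial_\eta W\preceq(1+\log^+\frac1\eta)e^{-a\eta}$.*

*Proof.* By (3.1), $|\nabla_vKf|_{\gamma-1}\lesssim|f|_\gamma$. Since $K$ commutes with rotations, the first bound follows from the preceding paragraph and the chain rule.

The equation $\xi_n\partial_\eta\Psi=W-\nu\Psi$ gives
$$\Psi(\eta)-\Psi(\eta')\preceq e^{-a\min(\eta,\eta')}\min\Big(1,\frac{|\eta-\eta'|}{|\xi_n|}\Big).$$
Bound the last factor by $|\eta-\eta'|^{1/2}|\xi_n|^{-1/2}$ and apply (6.1). This gives
$$W(\eta)-W(\eta')\preceq e^{-a\min(\eta,\eta')}|\eta-\eta'|^{1/2}.$$
Now insert this in the identity $\xi_n\partial_\eta\Psi=\int_0^\infty\nu e^{-\nu s}\big(W(\eta)-I_0(s)\big)ds$. Treating the two cases of (6.2) separately, we find
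$$\partial_\eta\Psi\preceq e^{-a\eta}\Big(|\xi_n|^{-1/2}+|\xi_n|^{-1}e^{-\nu_0\eta/(2|\xi_n|)}\Big).$$
One more application of (6.1) finishes the proof. ∎

**Lemma 6.** *For $x\in\bar\Omega$ and $\eta=d(x)/\varepsilon$,*
$$\mathcal B^\varepsilon\preceq e^{-a\eta},\qquad\mathsf k*_v|\mathcal B^\varepsilon-\Psi^\varepsilon|\preceq\varepsilon e^{-a\eta/2}.$$
*Consequently (2.7) holds, and*
$$(\varepsilon v\cdot\nabla+L)\mathcal B^\varepsilon=K(\Psi^\varepsilon-\mathcal B^\varepsilon)\preceq\varepsilon\omega,\qquad\mathcal B^\varepsilon=b\ \text{ on }\gamma_-.\tag{6.3}$$

*Proof.* Write $\mathcal B^\varepsilon(x,\xi)=\int_0^\infty e^{-\nu s}I(s)\,ds$, where
$$I(s)=K\Psi^\varepsilon(x-\varepsilon s\xi,\xi)\ \ (s<s_b),\qquad I(s)=\nu\,b(x_b,\xi)\ \ (s>s_b).$$
Since $d$ is $1$-Lipschitz, $I\preceq\Theta:=e^{-a\eta+as|\xi|}$. Also $e^{-\nu s}\Theta\le e^{-a\eta-\nu_0s/2}$. This proves the first bound. It also proves the second when $d(x)\ge r_0/2$.

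Let $d(x)<r_0/2$. Use (6.2) at $y=y(x)$, and note that $I_0\preceq\Theta$ too. Put $\tau=\eta-s\xi_n$ and $\lambda=C_1\varepsilon s^2|\xi|^2$. By Taylor's formula, we can choose $C_1$ so that, whenever $\varepsilon s|\xi|\le r_0/2$,
$$\big|d(x-\varepsilon s'\xi)/\varepsilon-(\eta-s'\xi_n)\big|\le C_1\varepsilon s'^2|\xi|^2\qquad(0\le s'\le s).\tag{6.4}$$

If $\varepsilon s|\xi|>r_0/2$, the crude bounds give $I-I_0\preceq\varepsilon s\Theta$. Otherwise there are three cases.

1. *$\tau<-2\lambda$.* By (6.4), $x-\varepsilon s\xi\notin\bar\Omega$, so $s>s_b$. Both rays have exited, and $|x_b-y|\le2\varepsilon s|\xi|$. Since $b$ is Lipschitz and $\Theta\ge1$, we get $I-I_0\preceq\varepsilon s\Theta$.

2. *$\tau>2\lambda$.* For $0<s'\le s$ we have $\eta-s'\xi_n\ge s'\tau/s>2C_1\varepsilon s'^2|\xi|^2$. So $s<s_b$ by (6.4), and neither ray has exited. Their scaled depths differ by at most $\lambda$, and both are at least $\max(\tau/2,\eta-s|\xi|)$. Their base points differ by $O(\varepsilon s|\xi|)$. Lemma 5 gives $I-I_0\preceq\varepsilon(s+s^2)(1+\log^+\frac1\tau)\Theta$.

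3. *$|\tau|\le2\lambda$.* Then $\xi$ lies in the thin set $|\xi_n-\eta/s|\le2C_1\varepsilon s|\xi|^2$, and we use $I-I_0\preceq\Theta$.

Powers of $|\xi|$ are absorbed by $\preceq$, so the cases combine to
$$\mathcal B^\varepsilon-\Psi^\varepsilon\preceq e^{-a\eta}\int_0^\infty e^{-\nu_0s/2}\Big[\varepsilon(s+s^2)\Big(1+\log^+\frac1{|\eta-s\xi_n|}\Big)+\Big(1+\frac{|\xi_n-\eta/s|}{\varepsilon s}\Big)^{-2}\Big]ds.\tag{6.5}$$
Apply (6.1) for fixed $s$. The bracket contributes $O\big(\varepsilon(s+s^2)(1+|\log s|)\big)$, uniformly in $\eta$. Integrating in $s$ proves the second bound.

Integrating that bound against $\langle v\rangle^k$ gives (2.7). Finally, (6.3) follows from (2.6). ∎

The sign of the curvature played no role in this proof.

## 7. Proofs of Theorems 2 and 3

**The interior expansion.** Let $f_0=\mathfrak m(p_0,u_0,\theta_0)$ and $\rho_0=p_0-\theta_0$. Let $D$ and $G$ be as in Theorem 3. Define $\mathfrak q$ by the expansion, valid in every $L^\infty_\gamma$,
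$$\frac{\mathcal M[1+\varepsilon\rho_0,\varepsilon u_0,1+\varepsilon\theta_0]-\mu}{\varepsilon\sqrt\mu}=f_0+\varepsilon\mathfrak q+O(\varepsilon^2).$$
Since $Q(\mathcal M,\mathcal M)=0$, we have $L\mathfrak q=\Gamma(f_0,f_0)$. Put
$$f_1=\mathfrak q+\mathfrak m(p_1,u_1,\theta_1)-G .$$
Then $v\cdot\nabla f_0+Lf_1=\Gamma(f_0,f_0)$. The fluxes of $f_1$ are
$$\langle v\sqrt\mu,f_1\rangle=u_1+\rho_0u_0,\qquad\langle B,f_1\rangle=\tfrac52(u_0\theta_0-\kappa\nabla\theta_0),$$
$$\langle v\otimes v\sqrt\mu,f_1\rangle=u_0\otimes u_0+(p_1+\rho_0\theta_0)I-\sigma D .$$
By (2.3), we therefore have $P(v\cdot\nabla f_1)=0$ provided
$$\operatorname{div}(u_1+\rho_0u_0)=0,\qquad p_1=\mathfrak p-\rho_0\theta_0+\text{const}.\tag{7.1}$$

In each case we construct an approximate solution $f_a\in X$. Let $\mathsf S=\varepsilon v\cdot\nabla f_a+Lf_a-\varepsilon\Gamma(f_a,f_a)$ be its residual, and $\mathsf h$ its error in the boundary condition. We will show
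$$[\mathsf S]+\|\mathsf h\|\lesssim\varepsilon^{1+\alpha}.\tag{7.2}$$

**In-flow ($\alpha=0$).** Take $u_1=-\rho_0u_0$, $\theta_1=0$, and $p_1$ as in (7.1). Set $f_a=f_0+\varepsilon f_1+\mathcal B^\varepsilon$. On $\gamma_-$ we have $\mathsf h=f_a-g=\varepsilon f_1$.

The terms of $\mathsf S$ without $\mathcal B^\varepsilon$ are
$$\varepsilon^2\big(v\cdot\nabla f_1-2\Gamma(f_0,f_1)-\varepsilon\Gamma(f_1,f_1)\big).$$
They are annihilated by $P$, and we put them in $\varepsilon S_2$. The terms containing $\mathcal B^\varepsilon$ are $O(\varepsilon\omega)$ by Lemma 6, and we put them in $S_1$. This proves (7.2).

**Diffuse reflection ($\alpha=1$).** Let $\mathfrak m(p_\infty,u_\infty,\theta_\infty)$ be the limit of the Milne solution with data $(G,0)$. Then $u_\infty\cdot n=0$.

The map $(D,\nabla\theta_0)\mapsto(u_\infty,\theta_\infty)$ is linear, and equivariant under the orthogonal maps that fix $n$. Under this group, the traceless tensor $D$ and the vector $\nabla\theta_0$ split into:

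* the scalars $n\cdot Dn$ and $\partial_n\theta_0$;
* the tangent vectors $(Dn)_{\rm tan}$ and $\nabla_{\rm tan}\theta_0$;
* one traceless tangential tensor.

By Schur's lemma, $(u_\infty,\theta_\infty)$ has the form (2.8). We prescribe $(u_1,\theta_1)=(u_\infty,\theta_\infty)$ on $\partial\Omega$.

Assuming (7.1), define
$$f_2=L^{-1}\big(2\Gamma(f_0,f_1)-v\cdot\nabla f_1\big)+q_2\sqrt\mu .$$
Its mass flux vanishes. Put $Z=2\Gamma(f_0,\mathfrak q-G)-v\cdot\nabla(\mathfrak q-G)$, which depends only on $f_0$. By (3.3), the condition $P(v\cdot\nabla f_2)=0$ reads
$$\operatorname{div}(u_0\otimes u_1+u_1\otimes u_0)-\sigma\Delta u_1+\nabla q=-\operatorname{div}\langle\hat A,Z\rangle,$$
$$\operatorname{div}(u_0\theta_1+\theta_0u_1)-\kappa\Delta\theta_1=-\tfrac25\operatorname{div}\langle\hat B,Z\rangle,$$
where $q=q_2-\frac23u_0\cdot u_1-\frac\sigma3\operatorname{div}u_1$.

The divergence constraint in (7.1) is compatible with the boundary values, since $u_0\cdot n=u_1\cdot n=0$. By nondegeneracy, the Fredholm alternative and elliptic regularity, there is a unique smooth solution $(u_1,\theta_1)$.

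Put $\rho_1=p_1-\theta_1$, and choose the constant in $p_1$ so that $\int\rho_1=0$. Set
$$f_a=f_0+\varepsilon(f_1+\mathcal B^\varepsilon)+\varepsilon^2f_2 .$$
Its total mass is $O(\varepsilon^2)$. We make it zero by adding a bounded constant to $q_2$.

The terms of $\mathsf S$ without $\mathcal B^\varepsilon$ are $O(\varepsilon^3)$ and annihilated by $P$. The others are $O(\varepsilon^2\omega)$. So $[\mathsf S]\lesssim\varepsilon^2$.

In terms of $f$, the boundary condition is
$$f-(Jf)\sqrt\mu-(1+\varepsilon Jf)g^\varepsilon=0,\qquad g^\varepsilon=\frac{\mathcal M[(1+\varepsilon\theta_w)^{-1/2},\varepsilon u_w,1+\varepsilon\theta_w]-\mu}{\varepsilon\sqrt\mu}.\tag{7.3}$$
Here $\|g^\varepsilon\|\lesssim1$ and $\int_{v\cdot n>0}g^\varepsilon\sqrt\mu\,v\cdot n\,dv=0$. Let $\mathsf h$ be the left side of the boundary condition (7.3) at $f=f_a$.

On $\partial\Omega$, compare $f_a$ with the function $f_*$ defined by
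$$\mu+\varepsilon\sqrt\mu f_*=\mathcal M[1+\varepsilon\rho_0+\varepsilon^2(p_1-p_\infty),\varepsilon u_w,1+\varepsilon\theta_w].$$
It satisfies (7.3) exactly and has zero normal mass flux. On $\gamma_-$ we have $f_1+\mathcal B^\varepsilon=\mathfrak q+(p_1-p_\infty)\sqrt\mu$, so $f_a-f_*=O(\varepsilon^2)$ there.

The normal mass fluxes of $f_0$, $f_1$, $f_2$ and $\Psi$ vanish on $\partial\Omega$. By (2.7), that of $f_a$ is $O(\varepsilon^2)$. Since the incoming flux of $f_a-f_*$ is $O(\varepsilon^2)$, so is its outgoing flux $J(f_a-f_*)$. Therefore $\|\mathsf h\|\lesssim\varepsilon^2$, and (7.2) is proved.

**The remainder.** The function $f=f_a+R$ solves the nonlinear problem exactly when
$$\varepsilon v\cdot\nabla R+LR-2\varepsilon\Gamma(f_0,R)=-\mathsf S+\varepsilon\Gamma\big(2(f_a-f_0)+R,R\big),$$
$$R-\alpha(JR)\sqrt\mu=-\mathsf h+\alpha\varepsilon(JR)g^\varepsilon\quad\text{on }\gamma_-,$$
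and $R$ has zero mass if $\alpha=1$.

When $\alpha=1$, the right sides satisfy the compatibility condition for every $R$. Indeed, $(\mathsf S,\mathsf h)$ does by the divergence theorem, and neither $\Gamma$ nor $g^\varepsilon$ contributes.

By (3.2) and Lemma 6,
$$[\varepsilon\Gamma(f_a-f_0,R)]\lesssim\varepsilon\|R\|,\qquad[\varepsilon\Gamma(R,R')]\lesssim\|R\|\|R'\|.$$
In the first bound, the layer goes into $S_1$ and the rest into $\varepsilon S_2$.

Invert the left side using the Proposition. On the ball $\|R\|\le\delta$, the resulting map has Lipschitz constant $O(\varepsilon+\delta)$. By (7.2), it sends $0$ to a point of norm $O(\varepsilon^{1+\alpha})$. So for a small fixed $\delta$ and small $\varepsilon$, it has a unique fixed point in this ball, and $\|R\|\lesssim\varepsilon^{1+\alpha}$. This gives the existence, the local uniqueness and the error bounds in both theorems.

**Positivity.** Write $F=F^+-F^-$ and $z=F^-/\sqrt\mu$, so that $0\leq z\le\varepsilon|f|$. The incoming values of $F$ are nonnegative. For diffuse reflection this holds because $1+\varepsilon Jf>0$.

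Since $\|f\|\lesssim1$, the collision frequency of $F$ is at least $\nu/2$. The symmetrized gain term satisfies $Q_+(F,F)\ge-2Q_+(F^+,F^-)$. Duhamel's formula therefore gives
$$z\le2\int_0^{s_b}e^{-\nu s/2}\,\Gamma_+(\sqrt\mu+\varepsilon|f|,z)(x-\varepsilon sv,v)\,ds\lesssim\langle v\rangle^{-\beta}\big(\nu^{-1}+\varepsilon\big)\|z\|.$$
On the support of $z$ we have $\sqrt\mu\lesssim\varepsilon$, so $\nu^{-1}=o(1)$ there as $\varepsilon\to0$. Hence $z=0$ for small $\varepsilon$.

**Optimality.** Take $g=\mathfrak m(0,0,\theta_b)$ with $\theta_b$ nonconstant. Then $\mathcal B^\varepsilon=0$ and $f_0=\mathfrak m(0,0,\theta_0)$, with $\theta_0$ harmonic. Suppose $\|f^\varepsilon-f_0\|=o(\varepsilon)$ along a sequence. Dividing (1.1) by $\varepsilon$ and passing to the limit in distributions gives $v\cdot\nabla f_0=\Gamma(f_0,f_0)$. Pairing with $\hat B$ gives $\nabla\theta_0=0$, a contradiction. ∎

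## 8. Proof of Theorem 4

The analogue of (2.5), with no flux parameter, is in [BSS] for $m=3$, and in [WG, §3] with zero force for $m=2$.

Lemmas 5 and 6 carry over with $\nu=\nu_0=1$ and with $\mathsf k*$ replaced by the average. Only the use of (6.1) needs comment. The variable $w\cdot n$ has a bounded density on $|w\cdot n|\le\frac12$, so there the arguments are unchanged. On $|w\cdot n|>\frac12$, the functions of $\xi_n$ in Lemma 5 are bounded, and the $s$-integral in (6.5) is already $O(\varepsilon)$. Thus
$$\overline{|\mathcal B^\varepsilon-\Psi^\varepsilon|}\lesssim\varepsilon e^{-ad/(2\varepsilon)}.\tag{8.1}$$

Let $\mathcal Lu=\varepsilon w\cdot\nabla u+u-\bar u$. This operator satisfies the comparison principle, because $u\mapsto T\bar u$ is positive and has norm less than $1$ on $L^\infty$. For a smooth function $\phi(x)$, put $\phi^\sharp=\phi-\varepsilon w\cdot\nabla\phi+\varepsilon^2(w\cdot\nabla)^2\phi$. Then
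$$\mathcal L\phi^\sharp=-\frac{\varepsilon^2}m\Delta\phi+\varepsilon^3(w\cdot\nabla)^3\phi .$$

Let $R=u^\varepsilon-U^\sharp-\mathcal B^\varepsilon$ and $c=\min(a/2,1/(2m))$. By (8.1),
$$|\mathcal LR|\lesssim\varepsilon\big(e^{-cd/\varepsilon}+\varepsilon^2\big),\qquad|R|\lesssim\varepsilon\ \text{ on }\gamma_-.$$

Let $\tilde d$ be smooth, positive in $\Omega$, and equal to $d$ near $\partial\Omega$. Take $\phi=-e^{-c\tilde d/\varepsilon}-|x|^2$. Then $\phi^\sharp$ is bounded uniformly in $\varepsilon$. Near the boundary,
$$\mathcal L\phi^\sharp\ge\big(c^2/m-c^3-C\varepsilon\big)e^{-cd/\varepsilon}+2\varepsilon^2 .$$
Elsewhere $\mathcal L\phi^\sharp=2\varepsilon^2$ up to an exponentially small error. So $\mathcal L\phi^\sharp\gtrsim e^{-cd/\varepsilon}+\varepsilon^2$ throughout $\Omega$ for small $\varepsilon$.

Comparing $\pm R$ with $C\varepsilon(\phi^\sharp+C)$ gives $|R|\lesssim\varepsilon$. This is the first bound of Theorem 4. The second follows by averaging and using (8.1). ∎
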